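\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\uc}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\NC}{\mathcal N}
\newcommand{\si}{\sigma}
\newcommand{\Ta}{\Theta}
\newcommand{\e}{\varepsilon}
\newcommand{\bv}{\mathbf v}
\newcommand{\bh}{\mathbf h}
\newcommand{\Lf}{\mathsf L}
\newcommand{\Rt}{\mathsf R}
\newcommand{\hG}{\widehat G}
\newcommand{\hC}{\widehat C}
\newcommand{\hh}{\hat h}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\itin}{it}

\title[Infinite ray connections]{Infinite ray connections and the existence of topological matings}
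\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Douady and Hubbard introduced the mating of two quadratic polynomials, in which their locally connected filled Julia sets are glued along the boundaries. The mating conjecture asserts, in particular, that the resulting space is a sphere unless the polynomials lie in conjugate limbs of the Mandelbrot set.

We show that this topological assertion is false. A dense and locally uncountable set of pairs of angles from non-conjugate limbs defines non-renormalizable polynomials with dendritic Julia sets for which the glued space is not Hausdorff. There are also polynomials outside the $1/2$-limb which have no topological mating with the airplane. The obstruction is an infinite ray connection. We also prove that postcritically finite polynomials from any two non-conjugate limbs can have arbitrarily long periodic ray connections, and that the topological mating does exist for almost every pair of angles from non-conjugate limbs.
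\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Write $P_c(z)=z^2+c$, denote its Julia set and filled Julia set by $J_c$ and $K_c$, and let $\M$ be the Mandelbrot set. Suppose that $J_c$ and $J_{c'}$ are connected and locally connected, and let $\gamma_c(x)$ be the landing point of the external ray of $P_c$ with angle $x$. Glue $K_c$ to $K_{c'}$ by identifying $\gamma_c(x)$ with $\gamma_{c'}(-x)$ for every $x$. If the quotient space is a sphere, the induced map is called the \emph{topological mating} of $P_c$ and $P_{c'}$. A rational map conjugate to it, conformally on the interiors of $K_c$ and $K_{c'}$, is a \emph{geometric mating}. Neither exists when $c$ and $c'$ lie in complex conjugate limbs of $\M$. The basic existence result is due to Rees, Shishikura and Tan.

\begin{theorem}[\cite{rees, shi, tan}]\label{t:rst}
Two postcritically finite quadratic polynomials from non-conjugate limbs have a topological and a geometric mating.
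\end{theorem}

The \emph{quadratic mating conjecture}, which goes back to Douady and Hubbard, says that local connectivity of the two Julia sets can replace postcritical finiteness here; see \cite[Conjecture 2.4]{jung}, and \cite{questions} for a survey. It is known, for example, for geometrically finite polynomials \cite{ht} and for polynomials with fixed Siegel disks of bounded type \cite{yz}. Aspenberg and Yampolsky \cite{ay} proved that the basilica $P_{-1}$ can be mated with every non-renormalizable polynomial outside the $1/2$-limb whose cycles are all repelling.

The first half of the conjecture is that the glued space is a sphere. This is a question about the following graph.

\begin{definition}
The \emph{ray graph} of $P_c$ and $P_{c'}$ has the vertex set $J_c\sqcup J_{c'}$ and, for each angle $x$, an edge joining $\gamma_c(x)$ to $\gamma_{c'}(-x)$. Its components are \emph{ray classes}. A simple path or cycle in it is a \emph{ray connection}, whose \emph{length} is the number of its edges.
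\end{definition}

The next theorem is due to A.~Epstein; see \cite[Propositions 4.3 and 4.12]{pm} and \cite[Proposition 2.5]{jung}.

\begin{theorem}\label{t:epstein}
If all ray classes are trees of uniformly bounded diameter, then the topological mating exists. If there is an infinite or a cyclic ray connection, then it does not exist.
\end{theorem}

Jung \cite{jung} verified the first condition for large explicit families. He also found pairs for which the glued space is not Hausdorff, but these lie in conjugate limbs. Sodr\'e \cite{sodre} studies ray connections of postcritically finite quadratic polynomials by means of automata, and Loukidou \cite{lou} studies infinite ones for expanding Thurston maps which are not rational. To our knowledge, it has remained open whether quadratic polynomials from non-conjugate limbs always have a topological mating.

We answer this question in the negative. Our approach comes from the study of cubic wandering triangles by Blokh, Curry and Oversteegen \cite{bco}. They work with critical portraits in place of polynomials and exploit two facts. First, a configuration of chords of definite size survives the passage to a limit of critical portraits. Second, the orbits of the critical chords alone can rule out renormalization, and so force the Julia set to be locally connected. We apply both facts to pairs of quadratic portraits, with ray connections in the role of triangles. Obtaining an object as a limit of objects which collapse at later and later times is an idea from \cite{bo, bco10}. What is new is a mechanism that makes the object longer at every step.

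The paper is arranged as follows. Section~\ref{s:prelim} translates ray connections into the language of critical portraits, and Section~\ref{s:relays} contains the inductive construction. The main results are in Section~\ref{s:family}. Pairs of non-renormalizable polynomials with dendritic Julia sets and a non-Hausdorff glued space form a dense, locally uncountable set of pairs of angles from non-conjugate limbs (Theorem~\ref{t:main}). The topological mating can fail even if one polynomial is the airplane or $P_{-2}$ (Theorem~\ref{t:airplane}), so the theorem of \cite{ay} does not extend from the basilica to the airplane. Periodic ray connections of postcritically finite pairs have unbounded length in any two non-conjugate limbs (Corollary~\ref{c:long}). On the other hand, almost every pair from non-conjugate limbs has a topological mating (Theorem~\ref{t:ae}). We use the standard definition of mating given above, and do not study the variant in which the gluing relation is replaced by its closure.

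\section{Preliminaries}\label{s:prelim}

\subsection{Critical portraits and links}

Let $\uc=\R/\Z$, with distance $d$, and let $\si(x)=2x$. The difference of two nearby points of $\uc$ is understood as a small real number, and \emph{between} refers to the shorter arc. We write $\omega(x)$ for the limit set of the orbit of $x$.

A quadratic \emph{critical portrait} is a diameter $\Ta_v=\si^{-1}(v)$, where $v\in\uc$. It cuts $\uc$ into two halves, with respect to which each angle $x$ has one-sided itineraries $\itin^+(x)$ and $\itin^-(x)$. The angle $v$ has \emph{aperiodic kneading} if neither $v$ nor its itinerary is periodic. Let $\sim_v$ be the smallest closed equivalence relation which identifies $x$ and $y$ whenever $\itin^+(x)=\itin^-(y)$.

\begin{theorem}[Kiwi \cite{kiwi04, kiwi05}]\label{t:kiwi}
Let $v$ have aperiodic kneading, and let $c$ be an accumulation point of the parameter ray with angle $v$. Then $\sim_v$ is an invariant lamination with finite classes, one of which contains $\Ta_v$. All cycles of $P_c$ are repelling, and $P_c|_{J_c}$ is monotonically semiconjugate to the map induced by $\si$ on $\uc/{\sim_v}$. If $J_c$ is locally connected, then $\gamma_c(x)=\gamma_c(y)$ if and only if $x\sim_v y$.
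\end{theorem}

Recall that the classes of an invariant lamination have disjoint convex hulls, that classes map onto classes, and that edges of the hulls map to edges or points. In particular, a $\sim_v$-class containing a rational angle consists of rational angles. If $J_c$ is locally connected for some $c$ as in Theorem~\ref{t:kiwi}, we call $v$ \emph{dendritic} and write $c(v)=c$. Strictly preperiodic angles $v$ are dendritic, and for them $P_{c(v)}$ is postcritically finite.

\begin{definition}
A pair $(x,y)$ of angles is \emph{$v$-unlinked} if $x$ and $y$ lie in the same closed half circle bounded by $\Ta_v$. It is a \emph{$v$-link} if $(\si^tx,\si^ty)$ is $v$-unlinked for all $t\ge0$. A link is \emph{degenerate} if $x=y$, and \emph{collapses} if some image of it is degenerate.
\end{definition}

\begin{lemma}\label{l:links}
Let $v$ have aperiodic kneading. The ends of a $v$-link are $\sim_v$-equivalent. If $v$ is not an end of a non-degenerate $v$-link, then any two $\sim_v$-equivalent angles form a $v$-link.
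\end{lemma}

\begin{proof}
Let $(x,y)$ be a link with $x\ne y$. Each of the two orbits meets $\Ta_v$ at most once. They cannot do so at different times $t<t'$, since $v$ and $\si^{t'-t}v$ would then have the same itinerary. If they do so at the same time, they hit different ends of $\Ta_v$, because $\si$ is injective on each open half circle; then $\itin^+(x)=\itin^-(y)$. If at most one of them meets $\Ta_v$, then $\itin^\pm(x)=\itin^\mp(y)$ for a suitable choice of sign.

For the second claim, note that edges of hulls of classes are links. So the class of $v$ is $\{v\}$ and $\Ta_v$ is a class. Hence every class lies in a closed half circle bounded by $\Ta_v$.
\end{proof}

\begin{lemma}\label{l:stable}
\begin{enumerate}
\item The set of triples $(x,y,v)$ such that $(x,y)$ is a $v$-link is closed.
\item Let $(x,y)$ be $h$-unlinked, with $d(\si x,h)>\delta$ and $d(\si y,h)>\delta$. If $x',y',v$ are within $\delta/3$ of $x,y,h$, then $(x',y')$ is $v$-unlinked.
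\item Let $\{x,y\}=\Ta_h$, and let $x',y',v$ be within $1/20$ of $x,y,h$. If $v$ lies in the closed arc between $\si x'$ and $\si y'$, then $(x',y')$ is $v$-unlinked.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear. In (2), move $x,y,h$ linearly to $x',y',v$; neither point ever meets the moving diameter. In (3), write $x'=A+\xi$ and $y'=A+\frac12+\eta$ with $A\in\Ta_v$ and $\xi,\eta$ small. The hypothesis and the conclusion both say that $\xi\eta\le0$.
\end{proof}

\subsection{Chains}

Every limb of $\M$ is cut off by two parameter rays, whose angles bound an open interval. Let $\NC\subset\uc^2$ be the open set of pairs $\bv=(v_0,v_1)$ such that $v_0$ and $v_1$ lie in the intervals of two different limbs. If both angles are dendritic, the \emph{polynomials of $\bv$} are $P_{c(v_0)}$ and $P_{\overline{c(v_1)}}$. They lie in non-conjugate limbs. Thanks to the complex conjugation, the edges $x$ and $y$ of their ray graph have a common vertex in the first Julia set if and only if $x\sim_{v_0}y$, and in the second if and only if $x\sim_{v_1}y$.

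From now on the index which distinguishes the two portraits is taken modulo $2$.

\begin{definition}
A finite or infinite sequence of angles $X=(X_0,X_1,\dots)$ is a \emph{chain of type $i$} for $\bv$ if its $r$-th pair $(X_r,X_{r+1})$ is a $v_{i+r}$-link for every $r$. The chain is \emph{reduced} if none of these links is degenerate.
\end{definition}

By Lemma~\ref{l:links}, a reduced chain for a dendritic pair is a path without backtracking in the ray graph. So Theorems~\ref{t:rst} and~\ref{t:epstein} give the following.

\begin{lemma}\label{l:pcf}
If both angles of $\bv\in\NC$ are strictly preperiodic, then every reduced chain for $\bv$ is finite and is a simple path in the ray graph.
\end{lemma}

\section{Relays}\label{s:relays}

For $X=(X_0,\dots,X_n)$ put
\[
X^*=(X_n,\dots,X_0),\quad \Lf X=(X_0,X_0,\dots,X_n),\quad \Rt X=(X_0,\dots,X_n,X_n).
\]
Thus $\Lf$ repeats the first entry and $\Rt$ repeats the last one. If $X$ is a chain of type $i$, then $X^*$ is a chain of type $i+n-1$. An \emph{orbit} in $\uc^{n+1}$ is a two-sided sequence $X(t)$, $t\in\Z$, with $X(t+1)=\si X(t)$ in each coordinate. The angles $X_r(t)$ are its \emph{entries}.

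The object that we carry through the induction is an orbit of chains leading from one periodic chain to another. On the way it gains a link at the right end, which grows out of a point, and loses a link at the left end, which collapses through the critical diameter.

\begin{definition}\label{d:relay}
A \emph{relay of order $m\ge0$} consists of a pair $\bh=(h_0,h_1)$ of distinct angles, periodic orbits $C^0,C^1$ in $\uc^{m+1}$, and orbits $G^0,G^1$ in $\uc^{m+2}$, such that the following holds for $i=0,1$.
\begin{itemize}
\item[(R1)] $(C^i)^*$ is a time shift of $C^{i+m-1}$.
\item[(R2)] Every $G^i(t)$ is a chain of type $i$ for $\bh$.
\item[(R3)] $G^i_0(0)=G^i_1(0)=h_i$ and $G^i_0(-1)\ne G^i_1(-1)$. No other entry of $G^i$, and no entry of $C^i$, equals $h_0$ or $h_1$.
\item[(R4)] For large $t$, the orbit $G^i$ coincides with a time shift of $\Lf C^{i+1}$.
\item[(R5)] There is $u^i\in\R^{m+2}$ such that $G^i(t)=\Rt C^i(t)+2^tu^i$ for all sufficiently negative $t$, and
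\[
\sgn u^i_r=(-1)^{i+r+1}\quad(0\le r\le m),\qquad \sgn(u^i_{m+1}-u^i_m)=(-1)^{i+m}.
\]
\end{itemize}
The relay is \emph{symmetric} if $C^1=-C^0$ and $G^1=-G^0$.
\end{definition}

We need two families of relays of order $0$. In both, the second part of (R3) follows by comparing the powers of $2$ in the denominators.

\begin{example}\label{e:dyadic}
Let $h_0\ne h_1$ be dyadic rationals in $(0,1)$ with the same denominator. Put $C^0=C^1=0$ and, for all $t\in\Z$,
\[
G^0(t)=2^t(h_0-1,\,h_0),\qquad G^1(t)=2^t(h_1,\,h_1-1).
\]
For $t<0$ both entries of $G^i(t)$ lie in $[(h_i-1)/2,\,h_i/2]$, and for $t\ge0$ they coincide. So this is a relay. It is symmetric if $h_1=1-h_0$.
\end{example}

\begin{example}\label{e:real}
Let $k\ge1$, $\kappa=4^{-k}/6$ and $h_0=\frac13-\kappa$. Let $C^0(t)$ equal $\frac13$ for even $t$ and $\frac23$ for odd $t$, and put
\[
G^0(t)=\Rt C^0(t)+2^t(-\kappa,\,1-\kappa),\qquad C^1=-C^0,\qquad G^1=-G^0 .
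\]
Here $\Ta_{h_0}=\{\frac16-\frac\kappa2,\frac23-\frac\kappa2\}$. Both entries of $G^0(t)$ lie in $[\frac14,\frac7{12}]$ for even $t\le-2$, and in $[\frac23-\frac\kappa8,\frac{19}{24}]$ for odd $t\le-3$. This gives (R2), and (R4) holds because $\si^{2k}h_0=\frac16$. So this is a symmetric relay. All its entries are at distance at least $\frac1{12}-\frac\kappa4$ from $\frac12$; the closest ones are $\pm G^0_1(-2)$.
\end{example}

The next lemma is the core of the paper.

\begin{lemma}\label{l:step}
Let $(\bh,C^i,G^i)$ be a relay of order $m$ and let $\e>0$. There are relays $(\hat\bh,\hC^i,\hG^i)$ of order $m+1$, with infinitely many different values of $\hh_0$, such that the following holds for $i=0,1$.
\begin{itemize}
\item[(a)] $\hG^i(t)$ is $\e$-close to $\Rt G^i(t)$ for $t=-1,0$, and $\hC^i(0)$ is $\e$-close to $G^i(0)$. The last two entries of $\hG^i(0)$ are distinct.
\item[(b)] Every entry of the new relay is $\e$-close to an entry of the old one.
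\item[(c)] The open arc $W_i$ between $\hC^i_0(0)$ and $\hC^i_1(0)$ contains $\hh_i$, and $\hC^i(0)$ is a chain of type $i$ for every $\bv\in W_0\times W_1$.
\item[(d)] The orbit of $\hh_i$ comes $\e$-close to $G^i_1(-1)$ and to $G^{i+1}_0(-1)$ at times greater than $1/\e$.
\end{itemize}
If the given relay is symmetric, the new ones can be taken symmetric.
\end{lemma}

\begin{proof}
Throughout, $j=i+m$. The entries of $G^0,G^1$ accumulate only on the finitely many entries of $C^0,C^1$. So by (R3) there is $\delta>0$ such that $d(h_0,h_1)>\delta$ and all entries other than $G^i_0(0),G^i_1(0)$ are farther than $\delta$ from $h_0$ and $h_1$. We use a large integer $N$; the symbols $O$ and $o$ refer to $N\to\infty$.

\smallskip
\noindent\emph{Step 1: the periodic orbits.}
We follow $G^i$ and come back along $(G^j)^*$, which also consists of chains of type $i$. By (R1), $(\Rt C^j)^*$ is a time shift of $\Lf C^{i+1}$. So by (R4) we can choose $N_i\ge N$ with
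\[
G^i(N_i)=(\Rt C^j(-N))^* .
\]
Put $s_i=N+N_i$ and $p_i=s_i+s_j$. Define a sequence $Y^i$ of period $p_i$ by
\[
Y^i(t)=G^i(t)\quad(-N\le t<N_i),\qquad Y^i(t+s_i)=G^j(t)^*\quad(-N\le t<N_j).
\]
Then $Y^i(t+s_i)=Y^j(t)^*$ for all $t$. By (R5), the error $E^i(t)=Y^i(t)-\si Y^i(t-1)$ equals $2^{-N}(u^j)^*$ for $t\equiv N_i$, equals $2^{-N}u^i$ for $t\equiv-N \pmod{p_i}$, and vanishes otherwise. Therefore
\[
\hC^i(t)=Y^i(t)+\sum_{k\ge1}2^{-k}E^i(t+k)
\]
is a periodic orbit within $O(2^{-N})$ of $Y^i$. It satisfies $\hC^i(t+s_i)=\hC^j(t)^*$, which is (R1) for order $m+1$.

Put $a_i=\hC^i_1(0)$ and $b_i=\hC^i_0(0)$; these are the ends of $W_i$. We have $\hC^i(0)=G^i(0)+2^{-s_i}((u^j)^*+o(1))$. Hence
\begin{equation}\label{eq:wake}
\sgn(b_i-a_i)=\sgn(u^j_{m+1}-u^j_m)=(-1)^i .
\end{equation}
Call $t$ a \emph{left pass} if $t\equiv0$, and a \emph{right pass} if $t\equiv s_i\pmod{p_i}$. An entry $Y^i_r(t)$ is within $\delta$ of $\{h_0,h_1\}$ in two cases only:
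\begin{itemize}
\item at a left pass, $Y^i_0=Y^i_1=h_i$ and $(\hC^i_0,\hC^i_1)=(b_i,a_i)$;
\item at a right pass, $Y^i_m=Y^i_{m+1}=h_j$ and $(\hC^i_m,\hC^i_{m+1})=(a_j,b_j)$.
\end{itemize}
The $r$-th pair of $\Rt Y^i(t)$ is $h_{i+r}$-unlinked, and adjacent pairs refer to different portraits. So parts (2) and (3) of Lemma~\ref{l:stable} give the following for large $N$.

\smallskip
\noindent\textbf{Claim A.} \emph{Let $\bv\in W_0\times W_1$ and $0\le r\le m+1$, and let $(x,y)$ be $o(1)$-close to the $r$-th pair of $\Rt Y^i(t-1)$. Then $(x,y)$ is $v_{i+r}$-unlinked, except possibly when $r=0$ and $t$ is a left pass, or $r=m$ and $t$ is a right pass. In these two cases it is $v_{i+r}$-unlinked provided that $v_{i+r}$ lies in the closed arc between $\si x$ and $\si y$.}
\smallskip

In particular, $\hC^i(0)$ is a chain of type $i$ for every $\bv\in W_0\times W_1$.

\smallskip
\noindent\emph{Step 2: the connecting orbits.}
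By (R4) there is $\tau=\tau_i=-N/2+O(1)$ with $G^i(N_i)=\Lf C^{i+1}(\tau)$. If we delete the first entry of $\Rt\hC^i(N_i)$, we get a tuple within $O(2^{-N})$ of $\Rt C^{i+1}(\tau)$. On the other hand,
\[
\hC^{i+1}(\tau)=\Rt C^{i+1}(\tau)+2^\tau u^{i+1}+O(2^{-N}).
\]
So at this moment we can switch from one periodic orbit to the other. For $1\le r\le m+2$ let
\[
w_r=\hC^{i+1}_{r-1}(\tau)-(\Rt\hC^i)_r(N_i)=2^\tau\bigl(u^{i+1}_{r-1}+o(1)\bigr).
\]
By (R5),
\begin{equation}\label{eq:signs}
\sgn w_r=(-1)^{i+r+1}\quad(1\le r\le m+1),\qquad \sgn(w_{m+2}-w_{m+1})=(-1)^{i+m+1}.
\end{equation}
Let $T$ be a large multiple of $p_0p_1$, chosen after $N$, and put $T_i=T+N_i$. For $1\le r\le m+2$ define
\[
\hG^i_r(t)=
\begin{cases}
(\Rt\hC^i)_r(t)+2^{t-T_i}w_r & \text{if } t\le T_i,\\
\hC^{i+1}_{r-1}(t-T_i+\tau) & \text{if } t\ge T_i .
\end{cases}
\]
Put $\hh_i=\hG^i_1(0)=a_i+2^{-T_i}w_1$. By \eqref{eq:wake} and \eqref{eq:signs}, $\hh_i\in W_i$ for large $T$, and different $T$ give different $\hh_i$. Finally, define
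\[
\hG^i_0(t)=
\begin{cases}
\hC^i_0(t)+2^t(\hh_i-b_i) & \text{if } t\le0,\\
\hG^i_1(t) & \text{if } t\ge0 .
\end{cases}
\]
In both definitions the two formulas agree at the common time, so $\hG^i$ is an orbit. It satisfies (R4) by construction. It satisfies (R5) by \eqref{eq:signs} and because $\sgn(\hh_i-b_i)=(-1)^{i+1}$.

\smallskip
\noindent\emph{Step 3: proof of (R2).}
For $t\ge T_i$ the tuple $\hG^i(t)$ belongs to $\Lf\hC^{i+1}$, and is a chain of type $i$ by Step 1. For $t\ge0$ the $0$-th pair is degenerate. All remaining pairs are $o(1)$-close to the corresponding pairs of $\Rt Y^i(t)$, uniformly in $T$. So only the two exceptional cases of Claim A need attention.

Let $t\le0$ be a left pass. Then
\begin{equation}\label{eq:left}
\hG^i_1(t)=a_i+2^t(\hh_i-a_i),\qquad \hG^i_0(t)=b_i+2^t(\hh_i-b_i),
\end{equation}
and $\hh_i$ lies in the closed arc between these points.

Let $t\le T_i$ be a right pass, with $t\le0$ if $m=0$. The signs found in Step 2 give
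\begin{equation}\label{eq:right}
\sgn\bigl(\hG^i_m(t)-a_j\bigr)=-(-1)^j,\qquad \sgn\bigl(\hG^i_{m+1}(t)-b_j\bigr)=(-1)^j .
\end{equation}
By \eqref{eq:wake} these two points lie outside $W_j$, on opposite sides of it. So $\hh_j$ lies between them. This proves (R2).

\smallskip
\noindent\emph{Step 4: proof of (R3).}
The points $\hG^i_0(-1)$ and $\hG^i_1(-1)$ are close to different ends of $\Ta_{h_i}$, so they are distinct. The only entries of $\hC^0,\hC^1$ near $h_0$ or $h_1$ are the ends of $W_0$ and $W_1$, and these differ from $\hh_0,\hh_1$. It remains to examine the entries of $\hG^i$ near $h_0$ or $h_1$ at passes $t<T_i$. We may ignore $\hG^i_0(t)$ for $t>0$, as it equals $\hG^i_1(t)$.

At a left pass, $\hG^i_0(t)$ and $\hG^i_1(t)$ equal $\hh_i$ only for $t=0$; indeed, the first formula of \eqref{eq:left} holds at all left passes $t<T_i$. If $m=0$, the entry $\hG^i_2(t)$ is also near $h_i$, and it equals $\hh_i$ only if $2^tw_2=w_1$. But $w_2/w_1=u^{i+1}_1/u^{i+1}_0+o(1)$. The latter quotient is not $1$ by (R5), and is not $0$ because $h_{i+1}$ is not an entry of $C^{i+1}$. Since $t$ is a multiple of $p_i\ge N$, the equality is impossible for large $N$.

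At a right pass, $\hG^i_m(t)$ and $\hG^i_{m+1}(t)$ lie outside $W_j$ by \eqref{eq:right}, whose second formula holds at all right passes $t<T_i$. The entry $\hG^i_{m+2}(t)$ belongs to the set $\{b_j+2^{-k}w_{m+2}\mid k\ge0\}$. This set does not depend on $T$ and can accumulate only at $b_j$, whereas $\hh_j\ne a_j$ and $\hh_j\to a_j$ as $T\to\infty$. So it does not contain $\hh_j$ for large $T$. This proves (R3).

\smallskip
Properties (a)--(c) are now immediate for large $N$. As for (d), the angle $\si^{T-1}\hh_i$ is close to $\hC^i_1(-1)$, hence to $G^i_1(-1)$. Later the orbit of $\hh_i$ passes infinitely often through $\hC^{i+1}_0(-1)$, which is close to $G^{i+1}_0(-1)$. If the given relay is symmetric, take $N_0=N_1$ and $\tau_0=\tau_1$.
\end{proof}

Now we pass to the limit.

\begin{lemma}\label{l:limit}
Given a relay of order $0$ and $\e>0$, there are uncountably many pairs $\bv$ within $\e$ of $\bh$ with the following properties.
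\begin{enumerate}
\item Each of $\omega(v_0)$ and $\omega(v_1)$ contains $\Ta_{v_0}\cup\Ta_{v_1}$.
\item Each $v_i$ lies in arbitrarily short open arcs whose ends form periodic $v_i$-links.
\item There is an infinite chain $z_0=v_0,z_1,z_2,\dots$ of type $1$ for $\bv$. Its entries are distinct and converge to an angle $z_\infty$ different from all of them.
\item Each $z_r$ is a limit of periodic angles whose orbits lie within $\e$ of the set of entries of the given relay.
\end{enumerate}
If the relay is symmetric, we may require $v_1=-v_0$.
\end{lemma}

\begin{proof}
We construct relays of all orders. Once the relay of order $m$ is known, choose $\rho_m>0$ and apply Lemma~\ref{l:step} with $\rho_m/2$ in place of $\e$. We take $\rho_0<\e$ and $\rho_m\le\rho_{m-1}/2$, so that all steps from order $m$ on move the angles in (a) by at most $\rho_m$ in total. For $m\ge1$ we also take $\rho_m$ so small that:
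\begin{itemize}
\item the distances between the points $G^0_1(0),\dots,G^0_{m+1}(0)$ exceed $3\rho_m$ (these points are distinct by (a) and induction);
\item the open conditions (c) and (d) of the preceding step still hold if $h_i$ is replaced by any angle within $\rho_m$ of it.
\end{itemize}

As $m\to\infty$, the pairs $\bh$ converge to some $\bv$, and the angles $G^0_{r+1}(0)$ converge to some $z_r$. By Lemma~\ref{l:stable}(1), $(z_r)$ is a chain of type $1$ for $\bv$. In terms of the relay of order $m$, the angle $z_r$ is within $\rho_m$ of $G^0_{r+1}(0)$ for $r\le m$, and within $\rho_m$ of $G^0_{m+1}(0)$ for $r\ge m$. This gives (3). Property (2) follows from (a) and (c), and (4) follows from (a) and (b).

The angles $G^i_1(-1)$ and $G^i_0(-1)$ converge to the two ends $A_i$ and $B_i$ of $\Ta_{v_i}$. By (d), $\omega(v_i)$ contains $A_i$ and $B_{i+1}$. It then contains $v_{i+1}=\si B_{i+1}$, and hence all of $\omega(v_{i+1})$. This proves (1).

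At each step there are at least two choices with different $\hh_0$. If the next $\rho_m$ is less than a third of the distance between them, different sequences of choices give different $v_0$.
\end{proof}

\section{Family of non-mateable pairs}\label{s:family}

We first check that the limit portraits come from polynomials with locally connected Julia sets. By \cite[Theorem 4.1]{bco} this is so for portraits with dense orbits. In degree two much less than density suffices.

\begin{lemma}\label{l:lc}
Let $\bv\in\NC$, and suppose that $\Ta_{v_{i+1}}\subset\omega(v_i)$ for $i=0,1$. Then both angles are irrational and dendritic. Moreover, both polynomials are non-renormalizable, in the sense that they lie in no small copy of $\M$.
\end{lemma}

\begin{proof}
The limit set of a rational angle is a cycle and contains no diameter, so both angles are irrational. Write $v=v_i$ and $v'=v_{i+1}$.

Suppose that the itinerary of $v$ is periodic. The orbit of any $x\in\omega(v)$ meets $\Ta_v$ at most once, and at all other times its itinerary agrees with a periodic sequence. For the two points of $\Ta_{v'}$ these periodic sequences eventually agree, and so are equal. But the two points lie in different open halves of $\uc\setminus\Ta_v$, a contradiction. Thus $v$ has aperiodic kneading.

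Let $c$ be as in Theorem~\ref{t:kiwi}. It is neither parabolic nor postcritically finite. Suppose that $c$ lies in a small copy of $\M$ with center $c'$. Let $U_1,\dots,U_n$ be the periodic bounded Fatou components of $P_{c'}$, with $c'\in U_1$. By Douady's description of tuning \cite{douady, milnor}, a parameter ray which accumulates on the copy, at a point other than its root or a postcritically finite tip, has its angle in $\gamma_{c'}^{-1}(\partial U_1)$. So $\gamma_{c'}(v)\in\partial U_1$, and $\gamma_{c'}$ maps $\omega(v)$ into $\bigcup\partial U_k$.

The rays with angles in $\Ta_{v'}$ therefore land at points $z\in\partial U_k$ and $-z\in\partial U_l$, which are not preperiodic. Distinct bounded Fatou components of $P_{c'}$ touch only at preperiodic points, so $U_k=-U_l$. These two periodic components then have the same image. Hence $k=l$, the component $U_k$ is critical, and $\gamma_{c'}(v')\in\partial U_1$. But all irrational angles in $\gamma_{c'}^{-1}(\partial U_1)$ lie in the interval of the limb containing $c'$. This contradicts $\bv\in\NC$.

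So $P_c$ is non-renormalizable and all its cycles are repelling. By Yoccoz's theorem \cite{hubbard}, $J_c$ is locally connected.
\end{proof}

\begin{theorem}\label{t:main}
Every non-empty open set $U\subset\NC$ contains uncountably many pairs $\bv$ such that:
\begin{enumerate}
\item the polynomials of $\bv$ are non-renormalizable, lie in non-conjugate limbs, and have dendritic Julia sets;
\item the ray class of the edge $v_0$ is an infinite ray connection and is not closed.
\end{enumerate}
In particular, the glued space is not Hausdorff and the topological mating does not exist. If $U$ meets the line $v_1=-v_0$, the two polynomials can be taken equal.
\end{theorem}

\begin{proof}
Choose $\bh\in U$ as in Example~\ref{e:dyadic}, symmetric in the last case, and apply Lemma~\ref{l:limit} with a small $\e$. Lemma~\ref{l:lc} gives (1).

The $\sim_{v_i}$-class of the irrational angle $v_i$ cannot meet or cross a periodic link. By Lemma~\ref{l:limit}(2) it is a single point. So a class which eventually maps to the critical class has exactly two points. By Thurston's No Wandering Triangles Theorem \cite{thurston}, a class with at least three points is precritical or preperiodic. Hence every class of irrational angles has at most two points.

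The angles $z_r$ are irrational because $z_0$ is. It follows that the edges of the ray class of $v_0$ are exactly $z_0,z_1,z_2,\dots$. This set does not contain its limit point $z_\infty$. Thus the preimage of a point under the continuous map from $\uc$ to the glued space is not closed.
\end{proof}

In the next theorem one of the polynomials is prescribed. If two periodic parameter rays land together, their \emph{wake} is the region which they cut off from the main cardioid.

\begin{theorem}\label{t:airplane}
Let $c\in\M$ lie in the closure of a wake with angles $\theta$ and $1-\theta$, where $\frac5{12}<\theta<\frac12$, and let $J_c$ be locally connected. Then there are uncountably many non-renormalizable quadratic polynomials with dendritic Julia sets, outside the $1/2$-limb, which have no topological mating with $P_c$.
\end{theorem}

Such a parameter $c$ lies in the $1/2$-limb, which is its own conjugate. With $\theta=\frac37$ the theorem applies to the airplane (the real polynomial whose critical point has period $3$) and to $P_{-2}$.

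\begin{proof}
Let $x\ne0$ be a periodic angle whose orbit avoids $[\theta,1-\theta]$. We claim that $\gamma_c(x)=\gamma_c(-x)$. This is true for $P_{-2}$, so the pairs $\{\pm\si^tx\}$ form an orbit portrait. By \cite[Theorem 1.2]{milnor} this portrait occurs throughout a wake bounded by two of its angles. That wake contains $-2$, the landing point of the parameter ray $\frac12$, and its angles lie outside $[\theta,1-\theta]$. So it contains $c$, and the claim follows.

Take the relay of Example~\ref{e:real} with $\frac1{12}-\frac\kappa4>\frac12-\theta$. Its angle $h_0$ is strictly preperiodic and less than $\frac13$, so it lies in the interval of a limb other than the $1/2$-limb. Hence $\bh\in\NC$. Apply Lemma~\ref{l:limit} with a small $\e$ to get a pair $\bv=(v_0,-v_0)\in\NC$ and a chain $(z_r)$. Lemma~\ref{l:lc} applies to $\bv$. By Lemma~\ref{l:limit}(4), the claim, and the continuity of $\gamma_c$, we have $\gamma_c(z_r)=\gamma_c(-z_r)$ for all $r$.

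Consider the ray graph of $P_c$ and $P_{\overline{c(v_0)}}$. For odd $r$ we have $z_r\sim_{v_0}z_{r+1}$. For even $r$ the pair $(z_r,z_{r+1})$ is a $(-v_0)$-link, so $-z_r\sim_{v_0}-z_{r+1}$. Thus the infinitely many edges
\[
z_0,\ -z_0,\ -z_1,\ z_1,\ z_2,\ -z_2,\ \dots
\]
lie in one ray class. Only finitely many rays land at any point of a locally connected Julia set \cite{kiwi02}, so this class contains an infinite ray connection. Theorem~\ref{t:epstein} completes the proof.
\end{proof}

The finite stages of the construction give long periodic connections.

\begin{theorem}\label{t:long}
For every $m\ge1$ there is an open dense set $\NC_m\subset\NC$ such that the polynomials of every dendritic pair $\bv\in\NC_m$ have a non-cyclic ray connection consisting of $m+1$ periodic rays.
\end{theorem}

\begin{proof}
Let $U\subset\NC$ be open and non-empty. Start from Example~\ref{e:dyadic} with $\bh\in U$, and make $m$ steps as in the proof of Lemma~\ref{l:limit}. By (a) and (c), the periodic tuple $C^0(0)$ of the relay of order $m$ is a reduced chain for all $\bv$ in an open box in $U$. Shrink the box so that the orbits of its entries avoid $\Ta_{v_0}$ and $\Ta_{v_1}$ for all $\bv$ in it. For a dendritic $v_i$, two periodic angles are $\sim_{v_i}$-equivalent exactly when they have the same itinerary. So the incidences among our $m+1$ edges are the same for all dendritic pairs in the box. The box contains a strictly preperiodic pair, and for it the edges form a simple path by Lemma~\ref{l:pcf}. Let $\NC_m$ be the union of all these boxes.
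\end{proof}

Strictly preperiodic pairs are dense in $\NC$. Pairs of angles with dense orbits are residual, and are dendritic by Lemma~\ref{l:lc}. This gives the following.

\begin{corollary}\label{c:long}
Any two non-conjugate limbs contain pairs of postcritically finite polynomials with arbitrarily long periodic ray connections. For a residual set of $\bv\in\NC$, the polynomials of $\bv$ have periodic ray connections of unbounded length.
\end{corollary}

So the sufficient condition of Theorem~\ref{t:epstein} holds only on a meager subset of $\NC$. We finish by showing that this subset nevertheless has full measure.

\begin{theorem}\label{t:ae}
For Lebesgue almost every $\bv\in\NC$, the ray classes are trees of uniformly bounded diameter, and the topological mating exists.
\end{theorem}

\begin{proof}
For almost every $\bv$ both angles have dense orbits, so $\bv$ is dendritic by Lemma~\ref{l:lc}. By the Borel--Cantelli lemma we may also assume the following for $i=0,1$.
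\begin{itemize}
\item[(T1)] There is $\kappa>0$ such that $d(\si^tv_i,x)\ge\kappa(t+1)^{-2}$ for all $t\ge0$ and $x\in\{0,v_0,v_1\}$, except when $t=0$ and $x=v_i$.
\item[(T2)] For all large $n$ there is $t\in[n,2n]$ with $d(\si^tv_i,0)\le n^{-1/2}$.
\end{itemize}
For (T2), split the binary digits between positions $n$ and $2n$ into blocks of length $\lceil\frac12\log_2n\rceil$; the probabilities that no block consists of zeros are summable in $n$.

The \emph{length} of a link is the distance between its ends. A $v_k$-link with an end $x$ near $0$ has length $O(d(x,0))$. Indeed, both ends stay in the closed half circle containing $0$ for $\log_2(1/d(x,0))-O(1)$ steps.

Let $\ell$ be a $v_k$-link which does not collapse. Call $s\ge1$ a \emph{return} of $\ell$ if $\si^{s-1}\ell$ is longer than $1/4$. Then the closed short arc of $\si^s\ell$ contains $v_k$. At all other times the short arc is the image of the preceding one and is twice as long. In particular, there are infinitely many returns.

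\smallskip
\noindent\textbf{Claim B.} \emph{The following holds for all large $n$, uniformly in $\ell$. Suppose that an end of $\si^{t_0}\ell$ is within $2^{-3n}$ of $v_i$, and that $\ell$ has a return no later than $t_0+n$. Let $t$ be as in (T2), and let $s$ be the last return with $s\le t_0+t$. Then either $s=t_0$ and $k=i$, or $s\le t_0-2^{n/3}$.}
\smallskip

Indeed, an end of $\si^{t_0+t}\ell$ is within $2n^{-1/2}$ of $0$. So its short arc lies within $O(n^{-1/2})$ of $0$. This arc contains $\si^lv_k$, where $l=t_0+t-s$. By (T1), $l\ge n^{1/5}$. If $s\ge t_0$, then
\[
d(\si^{s-t_0}v_i,v_k)\le2^{-n}+2^{-l},\qquad s-t_0\le2n,
\]
which contradicts (T1) unless $s=t_0$ and $k=i$. If $s<t_0$, then the short arc of $\si^{t_0}\ell$ has length at most $2^{-n}$ and contains $\si^{t_0-s}v_k$. So $d(\si^{t_0-s}v_k,v_i)\le2^{1-n}$, and (T1) gives $t_0-s\ge2^{n/3}$. This proves the claim.

It follows that neither $v_0$ nor $v_1$ is an end of a non-degenerate link of either type. Such a link could not collapse, by (T1), and would contradict Claim B with $t_0=0$ and $n$ large. By Lemma~\ref{l:links}, paths without backtracking in the ray graph are therefore the same as reduced chains. It suffices to bound the lengths of the latter.

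Take a finite reduced chain with at least two links. None of them collapses. Indeed, at the first collapse the image of the chain would contain $v_0$ or $v_1$, and would thus be constant; two adjacent links would then collapse at once, giving $v_0=v_1$.

Consider two adjacent links of the chain, after both have had a return. Call the length of a link at its latest return its \emph{current size}. If one of them returns with a small length $\lambda$, apply Claim B to the other with $n=\lfloor\frac13\log_2(1/\lambda)\rfloor$. The current size of the other link is then at most $2^{-2^{n/3}}\le\lambda^2$. This holds whenever $\lambda<\delta$, where $\delta>0$ depends only on $\bv$. Let $\mu$ be the minimum of $\delta$ and the two current sizes. Then $\mu$ never decreases, and once both links have returned again it is replaced by at least $\min(\delta,\sqrt\mu)$. So eventually $\mu=\delta$.

Let $Z_k$ be the compact invariant set of $v_k$-links all of whose images have length at least $\delta$. We have shown that some image of our chain has all its links in $Z_0$ and $Z_1$. If there were arbitrarily long reduced chains, compactness would give an infinite chain with links in these sets. The ends of links in $Z_k$ stay away from $v_k$. By Lemma~\ref{l:stable}(2), this would be an infinite reduced chain for all pairs near $\bv$, including strictly preperiodic ones. That contradicts Lemma~\ref{l:pcf}. Hence the ray classes are trees of bounded diameter, and Theorem~\ref{t:epstein} applies.
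\end{proof}

\end{document}
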